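\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\title{The Radon-Nikod\'ym property is determined by subspaces with a basis.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Banach space without the Radon-Nikod\'ym property has a closed subspace with a Schauder basis which also fails this property. Bourgain obtained the same conclusion in 1980 with a finite dimensional decomposition in place of a basis, and left the case of bases open.

We also show that a space with the Daugavet property does not embed into any space with the weak Radon-Nikod\'ym property. This solves a problem of Shvidkoy.
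\end{abstract}

\section{Introduction.}

A Banach space $X$ has the Radon-Nikod\'ym property (RNP) if every bounded operator $T:L_1[0,1]\to X$ is representable, that is, $Tg=\int g\varphi$ for some bounded Bochner measurable function $\varphi$. Equivalently, every uniformly bounded $X$-valued martingale converges almost everywhere (see \cite{DU}).

The RNP passes to closed subspaces, and one would like to detect its failure in a subspace that is as simple as possible. The following is known.

i) A space without the RNP has a separable subspace without it (see \cite{DU}).

ii) This subspace can be chosen to have a finite dimensional decomposition (Bourgain \cite{Bou}).

iii) Subspaces with a basis have been found in special cases, where the space fails a property weaker than the RNP, such as strong regularity or a point of continuity property (see \cite{GM, LS, Wes}).

Whether the subspace can always be chosen to have a basis is a question from the 1970s (see \cite{DU, Bou, LS}), and to our knowledge it has remained open. It cannot be settled by refining an arbitrary decomposition, since a space with a finite dimensional decomposition may have no basis \cite{Sz}. We answer it in the affirmative for all Banach spaces (Theorem \ref{main}).

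Our starting point is Shvidkoy's paper \cite{Shv} on the Daugavet property, an extreme form of failure of the RNP. He showed that in a Daugavet space one can choose vectors successively inside prescribed weak open sets, and asked whether such a space must fail even the weak Radon-Nikod\'ym property. We answer this question too (Theorem \ref{weak}). Both proofs grow a tree of vectors, confining all later choices to sets on which finitely many functionals are under control.

The obstacle in Theorem \ref{main} is that a divergent martingale may branch into many points at once, and their span need not have a good basis. We therefore run many copies of a martingale with small weights. If their average diverges, it does so by small steps. These steps can be dominated by vectors from copies of $\ell_1^N$ whose total contribution telescopes. If the averages converge, a single random choice at each branching already spans a space without the RNP.

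Section 2 deals with the average ranges of a non-representable operator. The division into two cases made there goes back to Bourgain \cite{Bou}; see also \cite{GGMS}. Lemma \ref{stab} is related to the construction of unconditional families in \cite{ADK}. In Section 3 we build a tree by Mazur's method of norming functionals and obtain two kinds of basic sequences from it. In Section 4 we show that one of them spans the required subspace. Section 5, which is independent of the others, treats Daugavet spaces.

All spaces are real, and $B(X)$ and $S(X)$ denote the unit ball and the unit sphere of $X$. By \emph{weights} we mean finitely many positive numbers with sum one. We use Pisier's theorem \cite{Pis} in the following form. Either $X$ has type $p$ for some $p>1$, that is, $\mathbb E\|\sum\pm x_i\|\le C(\sum\|x_i\|^p)^{1/p}$ for all finite families, or every finite codimensional subspace of $X$ contains, for every $N$, vectors $e_1,\dots,e_N$ with
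\begin{equation}\label{l1}
\frac12\sum|c_i|\le\Big\|\sum c_ie_i\Big\|\le\sum|c_i|\qquad(c\in\mathbb R^N).
\end{equation}
In the second case we say that $X$ has \emph{trivial type}.

\section{Average ranges.}

In Sections 2 and 3, $X$ is a separable space without the RNP. The letters $A$, $B$, $C$ with or without indices, when they denote sets, stand for subsets of $[0,1]$ of positive measure.

\begin{definition}
For an operator $T:L_1[0,1]\to X$, the \emph{average range} of $T$ over $A$ is the convex set
\[
D(A)=\Big\{Tg:\ g\ge0\text{ is simple},\ \int g=1,\ g=0\text{ outside }A\Big\}.
\]
\end{definition}

By Rieffel's criterion (see \cite[Section III.2]{DU}), $T$ is representable if for every $\varepsilon>0$ and every $A$ there is $B\subset A$ with $\diam D(B)<\varepsilon$.

\begin{lemma}\label{setup}
There are a set $\Gamma\subset B(X^*)$ with $\|x\|=\sup_{\gamma\in\Gamma}|\gamma(x)|$ for all $x\in X$, an operator $T:L_1[0,1]\to X$ with $\|T\|\le1$, a set $A_0$ and $\delta>0$ with the following properties. The function $T^*\gamma$ is simple for every $\gamma\in\Gamma$, $\diam D(A)>2\delta$ for every $A\subset A_0$, and one of two alternatives holds:
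\begin{enumerate}
\item[(I)] for every $A\subset A_0$ and $\varepsilon>0$ there are $A_1,\dots,A_K\subset A$ and weights $\lambda_j$ with $\diam\sum\lambda_jD(A_j)<\varepsilon$;
\item[(II)] $\diam\sum\lambda_jD(A_j)>2\delta$ for all $A_1,\dots,A_K\subset A_0$ and all weights $\lambda_j$.
\end{enumerate}
\end{lemma}

\pf Since $X$ is separable and infinite dimensional, there is a linearly independent norming sequence $\Gamma=(\gamma_r)$ in $B(X^*)$. Choose $u_r\in X$ with $\gamma_r(u_r)=1$ and $\gamma_j(u_r)=0$ for $j<r$.

Let $T_0$ be a non-representable operator. Simple functions are dense in $L_\infty$, so we can choose successively $s_r\in L_\infty$ such that $\|s_r\|_\infty\|u_r\|\le2^{-r}$ and
\[
T_0^*\gamma_r+\sum_{j\le r}\gamma_r(u_j)s_j
\]
is simple. Put $Tg=T_0g+\sum_j(\int gs_j)u_j$. The displayed function is $T^*\gamma_r$. The operator $T-T_0$ is representable, so $T$ is not. Rescale $T$ to have norm one.

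Rieffel's criterion gives $A_0$ and $\delta$ such that $\diam D(A)>2\delta$ for all $A\subset A_0$. If (I) fails for some $A$ and $\varepsilon$, we obtain (II) by replacing $A_0$ with $A$ and $\delta$ with $\min(\delta,\varepsilon/3)$.\eop

We fix $\Gamma$, $T$, $A_0$ and $\delta$. Note that $D(A_0)\subset B(X)$.

\begin{lemma}\label{move}
Assume (II). Let $x\in D(A_0)$, let $\Phi\subset\Gamma$ be finite and let $\varepsilon>0$. Then there are $y_1,\dots,y_K\in D(A_0)$ and weights $\lambda_j$ such that $\|\sum\lambda_jy_j-x\|<\varepsilon$, and $\|y_j-x\|>\delta$ and $\gamma(y_j)=\gamma(x)$ for all $j$ and all $\gamma\in\Phi$.
\end{lemma}

\pf Write $x=Tg$ as in the definition of $D(A_0)$. Let $\Psi\subset X^*$ be finite and $\eta>0$. Split the support of $g$ into finitely many sets $A_i$ on which $g$ and all $T^*\gamma$, $\gamma\in\Phi$, are constant, and all $T^*\psi$, $\psi\in\Psi$, oscillate by at most $\eta$.

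The set $U=\sum_i(\int_{A_i}g)D(A_i)$ contains $x$ and lies in $D(A_0)$. Every $y\in U$ satisfies $\gamma(y)=\gamma(x)$ for $\gamma\in\Phi$ and $|\psi(y-x)|\le\eta$ for $\psi\in\Psi$. By (II), some $y\in U$ has $\|y-x\|>\delta$. Thus $x$ is in the weak closure of
\[
\{y\in D(A_0):\ \|y-x\|>\delta,\ \gamma(y)=\gamma(x)\text{ for all }\gamma\in\Phi\}.
\]
By Mazur's theorem it is in the closed convex hull of this set.\eop

For a list $\mathbf A=(A_1,\dots,A_M)$ of subsets of $A_0$, with repetitions allowed, put
\[
\rho_{\mathbf A}(c)=\diam\sum c_iD(A_i)\qquad(c\in\mathbb R^M).
\]
This is a norm which is invariant under changes of signs. Hence it does not increase when some of the $c_i$ are replaced by zero, and
\[
2\delta\max|c_i|\le\rho_{\mathbf A}(c)\le2\sum|c_i|.
\]
We write $\mathbf B\le\mathbf A$ if $B_i\subset A_i$ for all $i$. In this case $\rho_{\mathbf B}\le\rho_{\mathbf A}$.

\begin{lemma}\label{stab}
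For every list $\mathbf A$ and every finite dimensional $G\subset X$ there are a list $\mathbf B\le\mathbf A$ and a finite set $\Phi\subset\Gamma$ such that:
\begin{enumerate}
\item[(a)] every $\gamma\in\Phi$ is constant on every $D(B_i)$;
\item[(b)] if $y=x+\sum c_iu_i$ with $x\in G$ and $u_i\in D(B_i)$, then
\[
\|y\|\le2\max_{\gamma\in\Phi}|\gamma(y)|\qquad\text{and}\qquad\rho_{\mathbf B}(c)\le4\|y\|;
\]
\item[(c)] $\rho_{\mathbf B}\le2\rho_{\mathbf C}$ for every list $\mathbf C\le\mathbf B$.
\end{enumerate}
\end{lemma}

\pf Give $G\times\mathbb R^M$ the norm $|(x,c)|=\|x\|+\sum|c_i|$. For $\mathbf B\le\mathbf A$ put
\[
N_{\mathbf B}(x,c)=\sup\Big\{\Big\|x+\sum c_iu_i\Big\|:\ u_i\in D(B_i)\Big\}.
\]
We have $N_{\mathbf B}(x,c)\ge\rho_{\mathbf B}(c)/2\ge\delta\max|c_i|$ and $N_{\mathbf B}(x,c)\ge\|x\|-\sum|c_i|$. Therefore
\[
\theta|(x,c)|\le N_{\mathbf B}(x,c)\le|(x,c)|,\qquad\theta=(1+2M/\delta)^{-1}.
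\]

Let $\eta=\min(\theta/6,\,2\delta/(5M))$. We treat the points $(x,c)$ of a finite $\eta$-net of the unit sphere of $G\times\mathbb R^M$ one after another. If $\mathbf B$ is the current list, choose $\gamma\in\Gamma$ and a sign $s$ such that the supremum of $s\gamma(x+\sum c_iu_i)$ over $u_i\in D(B_i)$ exceeds $N_{\mathbf B}(x,c)-\eta$. Replace each $B_i$ by a subset on which the simple function $T^*\gamma$ is constant and $sc_iT^*\gamma$ takes its largest essential value on $B_i$. Put $\gamma$ into $\Phi$.

At the end (a) holds, so
\[
q(x,c)=\max_{\gamma\in\Phi}\Big|\gamma\Big(x+\sum c_iu_i\Big)\Big|
\]
does not depend on the points $u_i\in D(B_i)$. Shrinking the sets does not increase $N_{\mathbf B}$, so $N_{\mathbf B}\le q+\eta$ on the net. On the whole sphere we get $N_{\mathbf B}\le q+3\eta\le q+N_{\mathbf B}/2$. Thus $N_{\mathbf B}\le2q$ and $\rho_{\mathbf B}\le2N_{\mathbf B}\le4q$, which gives (b). Both (a) and (b) survive further shrinking.

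Now take a finite $\eta$-net of $S(\ell_1^M)$. For each of its points $c$ in turn, shrink the list so that $\rho_{\mathbf B}(c)$ is within $\eta$ of its infimum over all smaller lists. This property also survives further shrinking. For the final list and every $\mathbf C\le\mathbf B$ we have $\rho_{\mathbf B}\le\rho_{\mathbf C}+5\eta\le2\rho_{\mathbf C}$ on $S(\ell_1^M)$.\eop

\begin{corollary}\label{type}
If $X$ has type $p>1$, there is a constant $C$ such that $\rho_{\mathbf B}(c)\le C(\sum|c_i|^p)^{1/p}$ for every list $\mathbf B$ given by Lemma \ref{stab}. In particular, alternative (II) cannot hold.
\end{corollary}

\pf Fix $u_i\in D(B_i)$. By (b) and sign invariance, $\rho_{\mathbf B}(c)\le4\,\mathbb E\|\sum\pm c_iu_i\|$, which gives the estimate. Applied to $M$ copies of $A_0$ with $c_i=1/M$, it yields convex combinations of diameter at most $CM^{1/p-1}$.\eop

\section{Construction of basic sequences.}

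We construct a finitely branching rooted tree $\mathcal T$. The length of a node $h$ is denoted by $|h|$, and the root has length $1$. For $s\le|h|$, the initial segment of $h$ of length $s$ is $h|s$. Each node $h$ will receive \emph{successors} $h1,\dots,hK$ of length $|h|+1$, with weights $\lambda_{h1},\dots,\lambda_{hK}$. The number $K$ depends on $h$.

The tree carries a second structure. The nodes with $2^n\le|h|<2^{n+1}$ form the $n$-th \emph{generation}. For $|h|\ge2$ put
\[
h^-=h|(|h|-1),\qquad\hat h=h|\lfloor|h|/2\rfloor .
\]
We call $\hat h$ the \emph{parent} of $h$. It belongs to the preceding generation, and all successors of a node have the same parent. Along any one branch of $\mathcal T$, the parent relation forms a binary tree.

The construction proceeds in steps $k=0,1,2,\dots$. Step $0$ creates the root. Then, for $n=1,2,\dots$, we go through the nodes $h$ with $2^n-1\le|h|\le2^{n+1}-2$ in order of increasing length. On each of them we spend one \emph{branching step}, which creates its successors. This produces the $n$-th generation, and is followed by one \emph{auxiliary step}, numbered $k_n$, which creates no nodes.

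After step $k$ we shall have a finite dimensional space $X_k\subset X$, a finite set $\Phi_k\subset\Gamma$, and a point $a_g^k\in D(A_0)$ for each node $g$ created so far. In case (I) we shall also have sets $A_g^k\subset A_0$ with $a_g^k\in D(A_g^k)$. Each step consists of a preparation and a completion.

\medskip\noindent\emph{Preparation of step $0$.} Put $G=\{0\}$ and $\Phi_{-1}=\emptyset$. In case (I) assign the set $A_0$ to the root. In case (II) assign to it a non-zero point of $D(A_0)$.

\medskip\noindent\emph{Preparation of a branching step $k$ at the node $h$.} Put $G=X_{k-1}$. Let $n$ be the generation of the future successors of $h$, and let $v$ be their parent. In case (I) choose successors $hj$, weights $\lambda_{hj}$ and sets $A_{hj}\subset A_v^{k-1}$ with
\begin{equation}\label{small}
\diam\sum_j\lambda_{hj}D(A_{hj})<2^{-n},
\end{equation}
and assign $A_{hj}$ to $hj$. In case (II) apply Lemma \ref{move} to $x=a_v^{k-1}$, $\Phi=\Phi_{k-1}$ and $\varepsilon=2^{-n}$. Assign the resulting points and weights to the successors $hj$.

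\medskip\noindent\emph{Preparation of the auxiliary step $k=k_n$.} If $X$ has trivial type, choose vectors $e_h^n$, indexed by the nodes with $2^n-1\le|h|<2^{n+1}$, which satisfy (\ref{l1}) and are annihilated by $\Phi_{k-1}$. Let $F_n$ be their span. Otherwise let $F_n=\{0\}$. Put $G=X_{k-1}+F_n$.

\medskip\noindent\emph{Completion of step $k$.} A node is \emph{old} if it was created before step $k$, and \emph{new} if it is created at step $k$.

In case (I), apply Lemma \ref{stab} to $G$ and to the list consisting of the sets $A_g^{k-1}$ of the old nodes and the sets just assigned to the new ones. This gives sets $A_g^k$ and a finite set $\Phi$. Choose any $a_g^k\in D(A_g^k)$, and put $\Phi_k=\Phi_{k-1}\cup\Phi$.

In case (II), put $a_g^k=a_g^{k-1}$ for old nodes, and let $a_g^k$ be the assigned point for new ones.

In both cases let $X_k$ be the span of $G$ and all the points $a_g^k$. In case (II) choose a finite set $\Phi_k\supset\Phi_{k-1}$ in $\Gamma$ such that
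\begin{equation}\label{norming}
\|y\|\le2\max_{\gamma\in\Phi_k}|\gamma(y)|\qquad(y\in X_k).
\end{equation}
In case (I) this inequality holds by Lemma \ref{stab}(b). The construction is complete.

\medskip
Let $a^0\ne0$ be the point attached to the root at step $0$. For $k\ge1$ put
\[
d_g^k=a_g^k-a_g^{k-1}\quad(g\text{ old}),\qquad b_h=a_h^k-a_{\hat h}^{k-1}\quad(h\text{ new}).
\]
In case (II) all $d_g^k$ are zero. Let $E_k$ be the span of these vectors, together with $F_n$ if $k=k_n$. Then $X_k=X_{k-1}+E_k$.

Moreover, $\Phi_{k-1}$ annihilates $E_k$. In case (I) this is because its members are constant on each $D(A_g^{k-1})$, and in case (II) it follows from Lemma \ref{move}. Hence, by (\ref{norming}), the sum $X_0+E_1+E_2+\cdots$ is direct, and the natural projections $P_k$ onto $X_k$ have norm at most $2$.

\begin{lemma}\label{block}
\begin{enumerate}
\item[(a)] $\delta/2\le\|b_h\|\le2$ for every node $h$ other than the root.
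\item[(b)] Let $y=\sum_gc_gd_g^k+\sum_hc'_hb_h+f\in E_k$, where $g$ runs over the old nodes, $h$ runs over the new ones, $f\in F_n$ if $k=k_n$, and $f=0$ otherwise. Then $\|\sum_{g\in S}c_gd_g^k\|\le8\|y\|$ for every set $S$ of old nodes.
\end{enumerate}
\end{lemma}

\pf In case (II) both statements are clear. In case (I) let $\rho_k$ be the norm associated with the list $(A_g^k)$. Since $b_h\in G+a_h^k$, Lemma \ref{stab}(b) gives $4\|b_h\|\ge\diam D(A_h^k)>2\delta$. This proves (a).

For (b), observe that $y\in G+\sum c_ga_g^k+\sum c'_ha_h^k$, and that $a_g^k$ and $a_g^{k-1}$ both lie in $D(A_g^{k-1})$. Using Lemma \ref{stab}(c) at step $k-1$ and Lemma \ref{stab}(b) at step $k$, we get
\[
\Big\|\sum_{g\in S}c_gd_g^k\Big\|\le\rho_{k-1}(c)\le2\rho_k(c,0)\le2\rho_k(c,c')\le8\|y\|.
\]
\eop

If $X$ has trivial type and $h$ belongs to generation $n\ge1$, put
\[
z_h=e_h^n-e_{h^-}^n .
\]

\begin{lemma}\label{basic}
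Form a sequence by starting with $a^0$ and listing, for $k=1,2,\dots$, first the non-zero vectors $d_g^k$ and then one of the following.
\begin{enumerate}
\item[(a)] The vector $b_h$, if step $k$ creates a node $h$ of a fixed branch $\omega$ of $\mathcal T$.
\item[(b)] The vectors $b_h+z_h$ for all nodes $h$ created at step $k$. Here $X$ is assumed to have trivial type.
\end{enumerate}
In each case the resulting sequence is basic, with basis constant at most $250$.
\end{lemma}

\pf All terms are non-zero. Let $y$ be a finite linear combination of them with $\|y\|=1$, and let $y'$ be a partial sum of $y$ which ends within step $k$. If $k=0$, then $y'=P_0y$, so assume $k\ge1$. Every component $(P_l-P_{l-1})y$ has norm at most $4$. By Lemma \ref{block}(b), any subsum of the terms of $y$ involving the vectors $d_g^l$, with $l$ fixed, has norm at most $32$.

(a) A step creates at most one node of $\omega$. So $y'$ is either $P_ky$, or $P_{k-1}y$ plus such a subsum. Thus $\|y'\|\le34$.

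(b) Let $k_{n-1}<k\le k_n$, where $k_0=0$. Denote by $c_h$ the coefficient of $b_h+z_h$ in $y$, and put $f=\sum c_hz_h$, the sum being over generation $n$. The component of $y$ in $E_{k_n}$ is $f$ plus a combination of the vectors $d_g^{k_n}$. Hence $\|f\|\le36$. If $|\cdot|_1$ denotes the $\ell_1$-norm of the coefficients with respect to $(e_h^n)$, then $|f|_1\le72$ by (\ref{l1}).

Let $S$ be the set of nodes of generation $n$ whose terms have been listed up to the end of $y'$. If $h\in S$, then $h^-\in S$ or $|h^-|=2^n-1$. Consider the linear map on $F_n$ which sends $e_h^n$ to $e_{h'}^n$, where $h'$ is the longest initial segment of $h$ that lies in $S$ or has length $2^n-1$. It is a contraction for $|\cdot|_1$. It fixes $z_h$ for $h\in S$ and annihilates the other $z_h$. Therefore $f_S=\sum_{h\in S}c_hz_h$ satisfies
\[
\|f_S\|\le|f_S|_1\le72 .
\]

Let $S_0$ consist of the nodes of $S$ created at step $k$. They have no successors in $S$, so for $h\in S_0$ the coefficient of $e_h^n$ in $f_S$ is $c_h$. Thus $\sum_{h\in S_0}|c_h|\le72$.

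Finally, $P_{k-1}y$ contains all the terms of $y$ listed before step $k$, except for their parts $c_hz_h$ with $h$ in generation $n$. So
\[
y'=P_{k-1}y+d+\sum_{h\in S_0}c_hb_h+f_S,
\]
where $d$ is a subsum of the terms involving the $d_g^k$. Consequently $\|y'\|\le2+32+144+72=250$.\eop

\section{The basis theorem.}

This section is devoted to our main result.

\begin{theorem}\label{main}
Every Banach space without the Radon-Nikod\'ym property has a closed subspace which has a Schauder basis and fails the Radon-Nikod\'ym property. The basis constant can be taken to be at most $250$.
\end{theorem}

We first record the form in which the RNP will be used. Let $\Omega$ be the set of branches of a finitely branching tree whose successors carry weights. Write $[h]$ for the set of branches through $h$. The weights define a probability $\mathbb P$ on $\Omega$ with $\mathbb P[hj]=\lambda_{hj}\mathbb P[h]$.

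\begin{lemma}\label{series}
Let $Y$ have the RNP, and let $Q_k$ be bounded operators on $Y$ converging pointwise to the identity. Let $V_k:\Omega\to Y$ be uniformly bounded functions, each depending on a finite initial segment of the branch. Suppose that $Q_kV_l=V_k$ for $k\le l$, and that $\int_{[h]}V_k\,d\mathbb P$ converges in norm for every node $h$. Then $V_k$ converges in norm almost everywhere.
\end{lemma}

\pf Let $\mathcal F_s$ be the algebra generated by the sets $[h]$ with $|h|=s$. The functions $M_s=\lim_l\mathbb E(V_l\mid\mathcal F_s)$ form a uniformly bounded martingale in $Y$, which converges almost everywhere to some $M$. For fixed $k$ and large $s$ we have $Q_kM_s=\mathbb E(V_k\mid\mathcal F_s)=V_k$. Hence $V_k=Q_kM\to M$ almost everywhere.\eop

\noindent\emph{Proof of Theorem \ref{main}.} Passing to the closure of the range of a non-representable operator, we may assume that the space $X$ is separable. Carry out the construction of Section 3, and suppose that all the sequences of Lemma \ref{basic} span spaces with the RNP. We shall reach a contradiction.

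Let $(\Omega,\mathbb P)$ be the space of branches of $\mathcal T$. Let $\Sigma$ be the set of sequences $\sigma=(r_0,r_1,\dots)$ with $r_0=1$ and $r_{n+1}\in\{2r_n,2r_n+1\}$, equipped with the fair coin measure. For $\omega\in\Omega$ and $\sigma\in\Sigma$, each of the nodes
\[
\omega|r_0,\quad\omega|r_1,\quad\omega|r_2,\quad\dots
\]
is the parent of the next. We call them the \emph{lineage} of $(\omega,\sigma)$. Put $\psi_k(\omega,\sigma)=a_g^k$, where $g$ is the last node of the lineage created by the end of step $k$. Then
\begin{equation}\label{incr}
\psi_k-\psi_{k-1}=\begin{cases}b_g&\text{if $g$ is created at step $k$,}\\ d_g^k&\text{otherwise.}\end{cases}
\end{equation}
The first possibility occurs infinitely often. By Lemma \ref{block}(a),
\begin{equation}\label{div}
\text{the sequence }(\psi_k(\omega,\sigma))_k\text{ diverges for every }(\omega,\sigma).
\end{equation}

Fix an integer $r$ with $2^m\le r<2^{m+1}$. Let $W_k^r(\omega)$ be the mean value of $\psi_k(\omega,\cdot)$ over the set $\Sigma_r=\{\sigma:r_m=r\}$. It is a finite convex combination, and it depends on a finite initial segment of $\omega$.

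\medskip\noindent\emph{Claim 1. For every node $h$, the integrals $\int_{[h]}W_k^r\,d\mathbb P$ converge in norm.}

It suffices to prove that $\int_{[h]}\psi_k(\omega,\sigma)\,d\mathbb P(\omega)$ converges uniformly in $\sigma$.

In case (I), take $n$ with $2^n>|h|$, and let $g$ be an extension of $h$ of length $r_n-1$. The sets attached to nodes decrease with the steps and along lineages. So $\psi_k(\omega,\sigma)\in D(A_{gj})$ whenever $k\ge k_n$ and $\omega\in[gj]$. The mean value of $\psi_k(\cdot,\sigma)$ over $[g]$ therefore lies in $\sum_j\lambda_{gj}D(A_{gj})$. Summing over $g$ and using (\ref{small}), we obtain
\[
\Big\|\int_{[h]}(\psi_k-\psi_l)\,d\mathbb P\Big\|\le2^{-n}\qquad(k,l\ge k_n).
\]

In case (II), the function $\psi_k(\cdot,\sigma)-\psi_{k-1}(\cdot,\sigma)$ is zero unless step $k$ is the branching step at a node $g$ of length $r_n-1$ for some $n\ge1$. In that event it equals $b_{gj}$ on $[gj]$ and vanishes outside $[g]$. By Lemma \ref{move}, $\|\sum_j\lambda_{gj}b_{gj}\|<2^{-n}$. If $2^n>|h|$, the integral of this function over $[h]$ thus has norm at most $2^{-n}\mathbb P[g]$. These bounds add up to at most $2^{-n}$ for each $n$, and Claim 1 follows.

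\medskip\noindent\emph{Claim 2. The sequence $(W_k^r(\omega))_k$ converges in norm for almost every $\omega$.}

For $n\ge m$, the values of $r_n$ on $\Sigma_r$ form an interval $J_n$ of $2^{n-m}$ integers, and they are equally likely.

Suppose first that $X$ has type $p>1$. By Corollary \ref{type} we are in case (I). For $n>m$ and all $k\ge k_n$,
\[
W_k^r(\omega)\in\sum_{s\in J_n}2^{m-n}D\big(A_{\omega|s}^{k_n}\big).
\]
By the same corollary, this set has diameter at most $C2^{(m-n)(1-1/p)}$. Hence the sequence is Cauchy for every $\omega$.

Now suppose that $X$ has trivial type. Let $Y$ be the closed span of the sequence in Lemma \ref{basic}(b), and let $Q_k$ be its basis projection onto the terms listed up to the end of step $k$. For given $(\omega,\sigma)$, add the vectors $z_g$ over the nodes $g$ of the lineage, other than the root, that have been created by the end of step $k$. Let $Z_k(\omega)$ be the mean value of this sum over $\sigma\in\Sigma_r$.

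The contribution to $Z_k(\omega)$ of a generation $n>m$ is
\[
2^{m-n}\sum_sz_{\omega|s}=2^{m-n}\sum_s\big(e^n_{\omega|s}-e^n_{\omega|(s-1)}\big),
\]
where $s$ runs over an initial interval of $J_n$. The sum telescopes, so the contribution has norm at most $2^{m-n+1}$. Each generation $n\le m$ contributes a vector of norm at most $2$. The contribution of generation $n$ no longer changes once $k\ge k_n$. It follows that $(Z_k)$ is uniformly bounded and converges uniformly on $\Omega$.

Put $V_k=W_k^r+Z_k$. Then $V_0=a^0$, and by (\ref{incr}) the difference $V_k-V_{k-1}$ is a combination of the vectors $d_g^k$ and $b_h+z_h$ listed at step $k$. So $V_k$ takes values in $Y$, and $Q_kV_l=V_k$ for $k\le l$. By Claim 1, the integrals of $V_k$ over each $[h]$ converge. Since $Y$ has the RNP, Lemma \ref{series} shows that $V_k$ converges almost everywhere. Therefore so does $W_k^r$, and Claim 2 is proved.

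\medskip
By Claim 2 there is a branch $\omega$ for which $(W_k^r(\omega))_k$ converges for every $r$. Let $Y'$ be the closed span of the sequence of Lemma \ref{basic}(a) associated with this branch, and let $Q'_k$ be its basis projections at the ends of the steps.

By (\ref{incr}), the functions $V'_k=\psi_k(\omega,\cdot)$ map $\Sigma$ into $B(Y')$ and satisfy $Q'_kV'_l=V'_k$ for $k\le l$. Their integrals over each cylinder $\Sigma_r$ converge, by the choice of $\omega$. Since $Y'$ has the RNP, Lemma \ref{series}, applied to the binary tree, shows that $\psi_k(\omega,\sigma)$ converges for almost every $\sigma$. This contradicts (\ref{div}).\eop

\begin{corollary}
A Banach space has the Radon-Nikod\'ym property if and only if the closed linear span of each of its basic sequences has this property.\hfill$\Box$
\end{corollary}

\noindent\textbf{Problem 1.} Can the basis constant in Theorem \ref{main} be made arbitrarily close to $1$?

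\section{Daugavet spaces and Pettis densities.}

A space $X$ has the Daugavet property if $\|Id+T\|=1+\|T\|$ for every rank one operator $T$ on $X$. Such a space fails the RNP \cite{Woj, KSSW}.

A space $Z$ has the weak Radon-Nikod\'ym property \cite{Mus} if, on every complete probability space, every $Z$-valued measure $\nu$ with $\|\nu(\cdot)\|\le\mathbb P(\cdot)$ has a Pettis density. In particular there is then a function $\varphi$ such that, for each $f\in Z^*$, the function $f\circ\varphi$ is measurable and is a density of $f\circ\nu$. For non-separable spaces this property is strictly weaker than the RNP, and it does not pass to subspaces.

Problem 2 of \cite{Shv} asks whether every Daugavet space fails the weak Radon-Nikod\'ym property. We show that all its superspaces fail it as well. The last step of the proof is the usual passage from independent families to non-measurable cluster points (compare \cite{Tal}).

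\begin{theorem}\label{weak}
If a Banach space $Z$ contains an isomorphic copy of a space with the Daugavet property, then $Z$ fails the weak Radon-Nikod\'ym property.
\end{theorem}

\pf After renorming $Z$ we may assume that it has a closed subspace $X$ with the Daugavet property. We use the following result of Shvidkoy \cite[Section 2]{Shv}. Given $y\in S(X)$ and $\varepsilon>0$, every non-empty relatively weakly open subset of $B(X)$ contains another one on which $\|v+y\|>2-\varepsilon$.

Let $E\ne\{0\}$ be a finite dimensional subspace of $X$. Applying this result successively to the points of an $\varepsilon$-net of $S(E)$, we find in each such open set a point $v$ with $\|v+e\|>2-2\varepsilon$ for all $e\in S(E)$. The triangle inequality then gives $\|ae+bv\|\ge(1-2\varepsilon)(a+b)$ for $a,b\ge0$. Hence, for every finite dimensional $E$ and every $\eta>0$, the set
\[
O(E,\eta)=\{v\in B(X):\ \|e+tv\|\ge(1-\eta)(\|e\|+|t|)\text{ for all }e\in E,\ t\in\mathbb R\}
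\]
is weakly dense in $B(X)$.

We construct a finitely branching tree with weights, points $x_s\in B(X)$, and relatively weakly open sets $U_s\subset B(X)$ containing $x_s$. At the root take $x_s=0$ and $U_s=B(X)$.

Let $s_1,\dots,s_q$ be the nodes of length $n$, and fix $\eta>0$ with $(1-\eta)^q\ge3/4$. For $i=1,\dots,q$, let $E_i$ be the span of the points already attached to the successors of $s_1,\dots,s_{i-1}$. By Mazur's theorem we can attach to the successors of $s_i$ points of $U_{s_i}\cap O(E_i,\eta)$, and weights, so that their weighted mean is within $2^{-n}$ of $x_{s_i}$. By repeating points we make all weights at most $1/2$.

Select one successor of each $s_i$, and let $y_i$ be the point attached to it. Then $\|\sum c_iy_i\|\ge\frac34\sum|c_i|$. So for every choice of signs $\theta_i$ there is $f\in B(Z^*)$ with $f(y_i)=\frac34\theta_i$ for all $i$. Let $\Psi_n$ be a finite set containing one such functional for each selection and each choice of signs. For a successor $s$ of $s_i$ put
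\[
U_s=\{x\in U_{s_i}:\ |f(x-x_s)|<1/4\text{ for all }f\in\Psi_n\}.
\]

The weights define an atomless probability $\mathbb P$ on the compact metric space $\Omega$ of branches. We pass to its completion. The functions $\xi_n(t)=x_{t|n}$ satisfy $\|\mathbb E(\xi_{n+1}\mid\mathcal F_n)-\xi_n\|\le2^{-n}$. Therefore $\nu(A)=\lim_n\int_A\xi_n\,d\mathbb P$ exists for cylinder sets, and by uniform boundedness for all measurable sets $A$. It is a measure with $\|\nu(A)\|\le\mathbb P(A)$. For each $f\in Z^*$, the sequence $f\circ\xi_n$ is a bounded martingale plus a uniformly convergent sequence. Hence it converges almost everywhere, and its limit is a density of $f\circ\nu$.

Suppose that $\nu$ has a Pettis density $\varphi:\Omega\to Z$. Since $\bigcup_n\Psi_n$ is countable, there is a set $\Omega_0$ of full measure on which $f(\varphi(t))=\lim_nf(\xi_n(t))$ for all $f\in\bigcup_n\Psi_n$.

Let $t_1,\dots,t_l$ be distinct points of $\Omega_0$, and let $\theta_1,\dots,\theta_l$ be signs. For large $n$ the nodes $t_i|n$ are distinct. So some $f\in\Psi_n$ satisfies $\theta_if(\xi_{n+1}(t_i))=3/4$ for all $i$. All later points on the branch $t_i$ lie in $U_{t_i|(n+1)}$, whence $\theta_if(\varphi(t_i))\ge1/2$.

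By weak$^*$ compactness, for every $S\subset\Omega_0$ there is $f\in B(Z^*)$ with $f\circ\varphi\ge1/2$ on $S$ and $f\circ\varphi\le-1/2$ on $\Omega_0\setminus S$. Thus every subset of $\Omega_0$ is measurable. This is impossible for the completion of an atomless Borel probability on a compact metric space.\eop

Kadets and Werner \cite{KW} constructed a Daugavet space with the Schur property. Every vector measure with values in their space has relatively compact range. By Theorem \ref{weak}, that space nevertheless embeds into no space with the weak Radon-Nikod\'ym property.

\end{document}
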